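\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\trop}{\mathrm{trop}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}

\title{Lagrangian Submanifolds and the Hodge Classes of the Gamma Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Gamma class defines a rational structure, and hence a notion of Hodge class, on the cohomology of a compact K\"ahler manifold at the large radius limit. We prove that in complex dimension at least three these Hodge classes are exactly the rational multiples of the classes of closed oriented Lagrangian submanifolds. The submanifolds can be taken connected, spin and, in the Calabi--Yau case, graded. For the Batyrev mirror pairs of toric Fano manifolds, we deduce that a tropical Hodge class has a Lagrangian lift on one side if and only if it comes from the motivic cohomology of the degenerate fibre on the other side. Both conditions can fail from dimension six on, because of the $\zeta(3)$ term of the Gamma class.
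\end{abstract}

\maketitle

\section{Introduction}
\label{section1}

The Gamma conjecture \cite{Hos,Iri09,KKP} predicts that the rational cohomology of the mirror of a Calabi--Yau manifold $X$ corresponds to the rational cohomology of $X$ twisted by the Gamma class. It has been approached through tropical geometry in \cite{AGIS} and \cite{Wang}. In the latter paper, Wang lifts a tropical curve to a coherent sheaf on one side of a local mirror pair and to a piecewise Lagrangian cycle on the other side, and shows that their central charges agree.

In this paper we ask which classes can be lifted to Lagrangian submanifolds, in any dimension. A rational structure determines a notion of Hodge class, so mirror symmetry suggests an answer. It is the noncommutative Hodge conjecture of \cite{KKP} applied to the Fukaya category; see also \cite{Kat}.

\begin{conjecture}[The Hodge Conjecture for the A-model]
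\label{conj}
Suppose $X$ is a compact Calabi--Yau manifold with a projective mirror. Then every Hodge class of the quantum connection of $X$, taken with its Gamma rational structure, is a rational linear combination of classes of objects of the Fukaya category.
\end{conjecture}

The Fukaya category is generated by graded spin Lagrangians equipped with bounding cochains. Conjecture \ref{conj} therefore poses a geometric problem, to find the Lagrangians, and a Floer-theoretic problem, to find the bounding cochains. We solve the geometric problem for all compact K\"ahler manifolds of dimension at least three. The answer is given by the Hodge classes at the large radius limit (Definition \ref{def_hodge}), which include those in Conjecture \ref{conj}. Throughout, homology is identified with cohomology by Poincar\'e duality.

\begin{theorem}
\label{thm_main}
Suppose $(X,\omega)$ is a compact connected K\"ahler manifold of complex dimension $n\geq3$, and let $\alpha\in H^n(X,\Q)$. Then the following are equivalent.
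\begin{enumerate}
\item $\alpha$ is a Hodge class of the Gamma structure.
\item $[\omega]\cdot\alpha=0$, and $\ch_{2k+1}(X)\cdot\alpha=0$ for all $k\geq0$.
\item $\alpha$ is a rational linear combination of classes of Lagrangian immersions of closed oriented manifolds.
\item A positive multiple of $\alpha$ is the class of a closed, connected, oriented, spin, embedded Lagrangian submanifold $L\subset X$.
\end{enumerate}
If the canonical bundle of $X$ is smoothly trivialized, then $L$ can also be taken graded.
\end{theorem}

The K\"ahler class need not be rational, and $X$ need not be simply connected. The proof has three steps. First, the odd zeta values in the Gamma class turn (1) into (2). Second, the formality of K\"ahler manifolds shows that (2) is the only rational obstruction to a formal Lagrangian immersion, so the Gromov--Lees $h$-principle applies. Third, we remove the double points. Ordinary Lagrangian surgery preserves the grading only at a double point of degree one. We use Lagrangian caps to construct a graded resolution of a double point of arbitrary degree (Lemma \ref{lemma_local}).

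\begin{remark}
\leavevmode
\begin{itemize}
\item For singular Lagrangians there is no condition on Chern classes. Wolfson \cite{Wol} proved that, when $[\omega]$ is integral, a class is represented by a Lagrangian cycle if and only if $[\omega]$ annihilates it. For Lagrangian surfaces, where $c_1$ is the additional obstruction to an immersion, see Schoen--Wolfson \cite{SW}. Local obstructions to smoothing Lagrangian cones are studied in \cite{HP}.
\item The description of Lagrangian immersions by Thom spectra is due to Eliashberg \cite{Eli} and Audin \cite{Aud}, and to Rathel-Fournier \cite{RF} in the non-exact case. Kontsevich \cite{Kon} proposed that the motivic Galois group acts on cohomology through the odd Chern characters. Kitchloo and Morava \cite{KM} related this proposal to the stable category of immersed Lagrangian correspondences. Theorem \ref{thm_main} identifies the invariants of $[\omega]$ and of these classes with the classes of embedded Lagrangians.
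\item Our resolution of double points extends the construction by Ekholm, Eliashberg, Murphy and Smith \cite{EEMS} of a Lagrangian $S^1\times S^2\subset\C^3$ with zero Maslov class. A cap is also glued to a non-exact filling in \cite{Yos}.
\item We do not construct bounding cochains, and we expect our Lagrangians to be obstructed. Thus we prove neither Conjecture \ref{conj} nor a new case of the classical Hodge conjecture. Lekili and Sheridan \cite{LS} discuss recent attempts to prove such cases from the $h$-principle, and explain why they fail at this point.
\end{itemize}
\end{remark}

We then pass to the mirror. Let $X$ be a product of smooth anticanonical hypersurfaces in toric Fano manifolds, of total dimension $n=2p$, with an integral K\"ahler class restricted from the ambient space. The Batyrev mirror of $X$ has a semistable degeneration with central fibre $Y_0$. An ambient class $\alpha\in H^n(X,\Q)$ with $[\omega]\cdot\alpha=0$ corresponds to a \emph{tropical Hodge class} $\alpha_\trop$. This is a class in the weight $n$ graded piece of the limit mixed Hodge structure of the mirror which is killed by the logarithm of the monodromy. The precise definitions are in Section \ref{section4}.

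\begin{theorem}
\label{thm_mirror}
In this situation the following are equivalent.
\begin{enumerate}
\item A positive multiple of $\alpha$ is the class of a closed graded spin Lagrangian submanifold of $X$.
\item $\alpha_\trop$ lifts to a Hodge class of the limit mixed Hodge structure of the mirror.
\item $\alpha_\trop$ is the class of an element of the motivic cohomology $H^{2p}_{\mathcal M}(Y_0,\Q(p))$.
\end{enumerate}
\end{theorem}

For a smooth variety, the group in (3) is the Chow group of cycles of codimension $p$. So a tropical class lifts to the symplectic side exactly when it lifts to the degenerate algebraic side. The proof uses the Gamma conjecture for these hypersurfaces, which is a theorem of Iritani \cite{Iri11}.

On a Calabi--Yau manifold of dimension at most five, the conditions on Chern characters in Theorem \ref{thm_main} hold automatically. In dimension six they do not.

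\begin{theorem}
\label{thm_example}
Suppose $X\subset\PP^3\times\PP^4$ is a smooth hypersurface of bidegree $(4,5)$, and $[\omega]=ax+by$, where $x,y$ are the hyperplane classes and $a,b$ are positive integers. Up to scale, there is a unique nonzero ambient class $\alpha\in H^6(X,\Q)$ with $[\omega]\cdot\alpha=0$. It satisfies the conditions of Theorems \ref{thm_main} and \ref{thm_mirror} if and only if $b=a$ or $b=2a$.
\end{theorem}

For all other $(a,b)$, Wolfson's theorem gives a Lagrangian cycle in this simply connected Calabi--Yau manifold which cannot be smoothed in its homology class, even if we allow multiples and immersions. Such a smoothing is expected in \cite{Wang} for lifts of tropical curves in local mirror symmetry, where the Chern classes vanish. The example shows that the analogous statement for Lagrangian cycles in compact Calabi--Yau manifolds is false.

Finally, the term $\zeta(3)\chi(X)$ in the periods of the mirror of a threefold \cite{CdGP} has the following symplectic counterpart.

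\begin{corollary}
\label{cor_threefold}
Suppose $X,X'$ are compact connected K\"ahler threefolds with $c_1=0$ and rational K\"ahler classes. There is a closed oriented Lagrangian submanifold of $(X\times X',-\omega\oplus\omega')$ with nonzero degree over $X'$ if and only if
$$
\frac{\chi(X)}{\int_X\omega^3}=\frac{\chi(X')}{\int_{X'}\omega'^3}.
$$
\end{corollary}

The plan of the paper is the following. Section \ref{section2} introduces the Gamma structure and computes its Hodge classes. Section \ref{section3} constructs the Lagrangians and proves Theorem \ref{thm_main} and Corollary \ref{cor_threefold}. Section \ref{section4} treats the mirror side and proves Theorems \ref{thm_mirror} and \ref{thm_example}. The resolution of double points is carried out in Appendix \ref{appendix}.

\section{The Gamma Structure and its Hodge Classes}
\label{section2}

Suppose $(X,\omega)$ is a compact connected K\"ahler manifold of dimension $n$, and let $x_1,\dots,x_n$ be the Chern roots of $TX$. We write $\omega$ also for the K\"ahler class. The Gamma class is $\widehat\Gamma_X=\prod_j\Gamma(1+x_j)$, and the rational structure of \cite{Iri09,KKP} at the large radius limit is $\widehat\Gamma_X\cdot(2\pi i)^{\deg/2}H^*(X,\Q)$. It is convenient to apply $(2\pi i)^{-\deg/2}$, which preserves the degree. This leads to
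$$
G_X=\prod_{j=1}^n\Gamma\Big(1+\frac{x_j}{2\pi i}\Big),\qquad
H_\Gamma=G_X\cdot H^*(X,\Q)\subset H^*(X,\C).
$$
Under mirror symmetry, $H^n(X,\C)$ corresponds to the sum of the spaces $H^{p,p}$ of the mirror. Multiplication by $\omega$ corresponds, up to sign, to the logarithm of the monodromy.

\begin{definition}
\label{def_hodge}
A \emph{Hodge class of the Gamma structure} is an element $\alpha\in H_\Gamma\cap H^n(X,\C)$ such that $\omega\cdot\alpha=0$.
\end{definition}

Such a class lies in $H^n(X,\Q)$, since $G_X$ has constant term $1$.

\begin{remark}
Suppose $X$ is Calabi--Yau. A Hodge class of the quantum connection is a rational, monodromy invariant flat section with values in $H^{\leq n}(X,\C)$. Its value at the large radius limit lies in $H_\Gamma\cap H^{\leq n}(X,\C)$ and is killed by $\omega$. By the hard Lefschetz theorem it has degree $n$, so it is a Hodge class in our sense.
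\end{remark}

\begin{proposition}
\label{prop_hodge}
A class $\alpha\in H^n(X,\Q)$ lies in $H_\Gamma$ if and only if $\ch_{2k+1}(X)\cdot\alpha=0$ for all $k\geq0$.
\end{proposition}

\begin{proof}
We split $\log\Gamma(1+y)=-\gamma y+\sum_{l\geq2}\zeta(l)(-y)^l/l$ into its even and odd parts, and use $\Gamma(1+y)\Gamma(1-y)=\pi y/\sin\pi y$. This gives
$$
G_X=\widehat A(X)^{1/2}e^{i\Theta},\qquad
\Theta=\frac{\gamma}{2\pi}\ch_1(X)+\sum_{k\geq1}\frac{(-1)^k(2k)!\,\zeta(2k+1)}{(2\pi)^{2k+1}}\ch_{2k+1}(X).
$$
Here $\widehat A(X)^{1/2}$ is rational and invertible, and $\Theta$ is real. Hence $\alpha\in H_\Gamma$ if and only if $e^{-i\Theta}\alpha$ is rational. This certainly holds if all $\ch_{2k+1}(X)$ annihilate $\alpha$.

Conversely, if $e^{-i\Theta}\alpha$ is rational, then its imaginary part $-\sin(\Theta)\alpha$ vanishes. Since $\sin(\Theta)/\Theta$ is invertible, $\Theta\alpha=0$. The terms of $\Theta\alpha$ lie in different degrees, and all the numerical coefficients are nonzero. So each $\ch_{2k+1}(X)\cdot\alpha$ vanishes.
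\end{proof}

\begin{proposition}
\label{prop_necessary}
The class of a Lagrangian immersion $f:L\to X$ of a closed oriented manifold is a Hodge class of the Gamma structure.
\end{proposition}

\begin{proof}
We have $f^*\omega=0$. The bundle $f^*TX\cong TL\otimes\C$ is isomorphic to its conjugate, so $f^*\ch_{2k+1}(X)=0$. By the projection formula all these classes annihilate $f_*1$, and Proposition \ref{prop_hodge} applies.
\end{proof}

\section{Hodge Classes through Lagrangian Submanifolds}
\label{section3}

In this section we prove the converse of Proposition \ref{prop_necessary}. We first recall the facts about Lagrangian immersions that we need.

\subsection{Background on Lagrangian Immersions}

Suppose $X$ is a symplectic $2n$-manifold with a compatible almost complex structure, and $L$ is an oriented $n$-manifold. A \emph{formal Lagrangian immersion} is a map $f:L\to X$ together with an isomorphism of complex vector bundles $\Phi:TL\otimes\C\to f^*TX$. A Lagrangian immersion defines one, with $\Phi$ the complexification of $df$.

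Given a nowhere vanishing $(n,0)$-form $\Omega$, a \emph{grading} \cite{Sei} of $(f,\Phi)$ is a continuous function $\theta:L\to\R$ such that $e^{-i\theta}\Phi^*\Omega$ is a positive real volume form on $L$. Gradings are carried along homotopies of $(f,\Phi)$, and along deformations of the almost complex structure and of $\Omega$. In particular, in a contractible Darboux chart we may compute them with the standard structures of $\C^n$.

\begin{theorem}[Gromov \cite{Gro}, Section 3.4.2; Lees \cite{Lees}]
\label{thm_GL}
A formal Lagrangian immersion $(f,\Phi)$ with $f^*[\omega]=0$ is homotopic to a Lagrangian immersion. Suppose it is already a Lagrangian immersion near a closed domain $A\subset L$, and $[f^*\omega]=0$ in $H^2(L,A;\R)$. Then the homotopy can be taken constant on $A$.
\end{theorem}

\subsection{From a Hodge Class to a Lagrangian Immersion}

From now on $X$ is compact, connected and K\"ahler, $n\geq3$, and $\alpha$ satisfies condition (2) of Theorem \ref{thm_main}.

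Write $[\omega]=\sum_{j=1}^rc_jw_j$, where the $w_j$ are integral classes and the real numbers $c_j$ are linearly independent over $\Q$. The classes $w_j\alpha$ are rational and $\sum_jc_jw_j\alpha=0$, so each $w_j\alpha$ vanishes. Thus $\alpha$ is annihilated by the ideal
$$
I=(w_1,\dots,w_r,\ch_1(X),\ch_3(X),\ch_5(X),\dots)\subset H^*(X,\R).
$$
Let $\xi$ be the universal stable bundle on $B\mathrm{Spin}$. We define $B$ to be the homotopy fibre of the map
$$
(TX-\xi\otimes\C,\ w_1,\dots,w_r):X\times B\mathrm{Spin}\longrightarrow BU\times K(\Z^r,2),
$$
and we let $q:B\to X$ be the projection. The space $B$ is connected.

\begin{lemma}
\label{lemma_formal}
The homology class dual to $\alpha$ lies in the image of $q_*:H_n(B,\Q)\to H_n(X,\Q)$.
\end{lemma}

\begin{proof}
We have $H^*(B\mathrm{Spin},\R)=\R[s_1,s_2,\dots]$, where $s_k=\ch_{2k}(\xi\otimes\C)$. The fibration $B\to X\times B\mathrm{Spin}$ is pulled back from the path fibration of a simply connected space with polynomial real cohomology. In particular, the fundamental group of its base acts trivially on the cohomology of the fibre. Hence the real cohomology of $B$ is computed by the Koszul model (\cite{Hal}, Theorem 20.3)
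$$
\mathcal A^*(X)\otimes\R[s_1,s_2,\dots]\otimes\Lambda(u_1,\dots,u_r,y_1,y_2,\dots),
$$
$$
du_j=w_j,\qquad dy_{2k+1}=\ch_{2k+1}(X),\qquad dy_{2k}=\ch_{2k}(X)-s_k.
$$
Here $\mathcal A^*(X)$ is the de Rham algebra, and we have chosen closed forms representing the classes on $X$.

Up to isomorphism, this model depends only on the cohomology classes of the chosen forms. Replacing $\mathcal A^*(X)$ by a quasi-isomorphic commutative differential graded algebra does not change its cohomology, as one sees by filtering by the number of odd generators. Since $X$ is K\"ahler, $\mathcal A^*(X)$ is connected to $(H^*(X,\R),0)$ by quasi-isomorphisms of algebras which induce the identity on cohomology \cite{DGMS}. So we may replace $\mathcal A^*(X)$ by $H^*(X,\R)$. Call the resulting model $C$.

There is a homomorphism of algebras $C\to H^*(X,\R)/I$ which is the quotient map on $H^*(X,\R)$ and satisfies
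$$
u_j\mapsto0,\qquad y_k\mapsto0,\qquad s_k\mapsto\ch_{2k}(X).
$$
It kills the differential of every generator, so it is a chain map to a complex with zero differential. Thus the quotient map $H^*(X,\R)\to H^*(X,\R)/I$ factors through $q^*$, and $\ker q^*\subset I$.

It follows that $\int_X\alpha\beta=0$ for every $\beta\in\ker q^*$. By duality, $\alpha$ lies in the image of $H_n(B,\R)$. Since $\alpha$ is rational, it lies in the image of $H_n(B,\Q)$.
\end{proof}

\begin{proposition}
\label{prop_immersion}
A positive multiple of $\alpha$ is the class of a Lagrangian immersion of a closed connected spin manifold. If a nowhere vanishing $(n,0)$-form $\Omega$ is given, the immersion can be taken graded.
\end{proposition}

\begin{proof}
Consider closed $n$-manifolds $L$ with a map $g:L\to B$ and a stable isomorphism $TL\cong g^*\xi$. By the Pontryagin--Thom theorem, their bordism group is the $n$-th homotopy group of the Thom spectrum of $-\xi$ over $B$. The rational Hurewicz theorem and the Thom isomorphism identify this group, tensored with $\Q$, with $H_n(B,\Q)$, by sending $(L,g)$ to $g_*[L]$.

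By Lemma \ref{lemma_formal} there is such a pair $(L,g)$ for which $f=q\circ g$ represents a positive multiple of $\alpha$. Since $B$ is connected, we can make $L$ nonempty and connected by adding a null-bordant sphere and taking connected sums. By the definition of $B$, the manifold $L$ is spin, $f^*[\omega]=0$, and $TL\otimes\C$ is stably isomorphic to $f^*TX$. Complex bundles of rank $n$ on an $n$-dimensional complex are in the stable range, so there is an isomorphism $\Phi:TL\otimes\C\to f^*TX$.

The bundle $TL\otimes\C$ has real rank $2n>n$, so it has a trivial complex line as a summand. Therefore every function $L\to\C^*$ is the determinant of an automorphism of it. If $\Omega$ is given, we compose $\Phi$ with such an automorphism to make $\Phi^*\Omega$ positive, and then $\theta=0$ is a grading. Now apply Theorem \ref{thm_GL}.
\end{proof}

\subsection{From a Lagrangian Immersion to a Lagrangian Submanifold}

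We remove the double points one at a time, using the following local statement.

\begin{lemma}
\label{lemma_local}
Suppose $n\geq3$, and $P_0,P_1\subset\C^n$ are transverse Lagrangian planes with arbitrary gradings. Then there is a connected, properly embedded, graded, spin Lagrangian submanifold $H\subset\C^n$ which agrees with $P_0\cup P_1$, as a graded Lagrangian, outside a compact set.
\end{lemma}

The proof is given in Appendix \ref{appendix}.

\begin{proof}[Proof of Theorem \ref{thm_main}]
Conditions (1) and (2) are equivalent by Proposition \ref{prop_hodge}. Clearly (4) implies (3), and (3) implies (1) by Proposition \ref{prop_necessary}.

Suppose (2) holds, and take the immersion of Proposition \ref{prop_immersion}. After a small perturbation, its only singularities are finitely many transverse double points. Around each of them there is a Darboux ball in which the immersion is a union $P_0\cup P_1$ of transverse planes. If the immersion is graded, the two planes inherit gradings. Otherwise we choose any gradings which induce their orientations.

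Replace $P_0\cup P_1$ by $\varepsilon H$, where $H$ is given by Lemma \ref{lemma_local} and $\varepsilon$ is so small that the change takes place inside the ball. After doing this at every double point, we have a closed, connected, oriented, embedded Lagrangian. It is graded if the immersion was. It is spin, because its pieces are spin and are glued along spheres $S^{n-1}$, which have unique spin structures. Its homology class has not changed, since each modification adds a cycle contained in a ball. This proves (4).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_threefold}]
Write $\ch_3(X)=c\,\omega^3$ and $\ch_3(X')=c'\omega'^3$. Since $\ch_3=c_3/2$ when $c_1=0$, the stated condition is $c=c'$. Give $X$ the conjugate complex structure. Then $X\times X'$ has K\"ahler class $\omega'-\omega$, and its only odd Chern character is $c'\omega'^3-c\,\omega^3$.

If $L$ exists, then $\int_L\omega^3=\int_L\omega'^3\neq0$ and $\int_L(c'\omega'^3-c\,\omega^3)=0$, so $c=c'$. Conversely, the rational class $\alpha=\sum_{j=0}^3\omega^j\omega'^{3-j}$ satisfies
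$$
(\omega'-\omega)\alpha=0,\qquad(c'\omega'^3-c\,\omega^3)\alpha=(c'-c)\,\omega^3\omega'^3.
$$
If $c=c'$, then Theorem \ref{thm_main} represents a multiple of $\alpha$ by a Lagrangian submanifold. Its degree over $X'$ is nonzero because $\alpha\,\omega'^3\neq0$.
\end{proof}

\section{Relation to the Batyrev Mirror}
\label{section4}

Suppose $Z$ is a smooth toric Fano variety of dimension at least three, with primitive ray generators $v_j$ and toric divisors $D_j$. Let $X\subset Z$ be a smooth anticanonical hypersurface, whose K\"ahler class is the restriction of an ample divisor $\sum_j\lambda_jD_j$ with $\lambda_j\in\Z$. The Batyrev mirror is the family of hypersurfaces
\begin{equation}
\label{eq_mirror}
Y_t^\circ=\Big\{z\in(\C^*)^{\dim Z}\ \Big|\ \sum_jt^{\lambda_j}z^{v_j}=1\Big\},\qquad0<|t|\ll1.
\end{equation}
More generally, we allow $X$ to be a finite product of such hypersurfaces, and then $Z$ and $Y^\circ_t$ denote the corresponding products. We assume that $n=\dim X=2p$ is even.

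Let $A^*\subset H^*(X,\Q)$ be the ambient cohomology, that is, the image of $H^*(Z,\Q)$. Let $V_t=W_nH^n(Y_t^\circ,\Q)$ be the image of the cohomology of any smooth compactification. We write $V_{\lim}$ for the limit mixed Hodge structure of $V_t$, and $N$ for the logarithm of the monodromy.

\begin{theorem}[Iritani \cite{Iri11}, Theorem 6.9]
\label{thm_iritani}
There is an isomorphism $V_{\lim}\otimes\C\cong A^*\otimes\C$ under which the rational structure is $G_X\cdot A^*$, the Hodge filtration is $F^k=A^{\leq2(n-k)}\otimes\C$, and $N=\pm\omega$.
\end{theorem}

The cited theorem is an isomorphism of variations of Hodge structure for one hypersurface, and we have stated its limit at $t=0$ in the normalization of Section \ref{section2}. The case of a product follows from the K\"unneth formula.

The ring $A^*$ satisfies Poincar\'e duality, by the Lefschetz theorems. Since multiplication by $\omega^k$ is injective on $A^{n-k}$, it also satisfies the hard Lefschetz theorem. So the monodromy weight filtration is $W_{2k}=A^{\geq2(n-k)}\otimes\C$, and $\gr^W_nV_{\lim}=A^n$ as rational vector spaces.

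\begin{definition}
A \emph{tropical Hodge class} is an element of the kernel of $N:\gr^W_nV_{\lim}\to\gr^W_{n-2}V_{\lim}$. For $\alpha\in A^n$ with $\omega\cdot\alpha=0$, we denote the corresponding tropical Hodge class by $\alpha_\trop$.
\end{definition}

\begin{remark}
The name comes from two results which we do not use. For a degeneration with smooth tropical limit, $\gr^W_{2p}H^{2p}_{\lim}$ is the tropical cohomology group $H^{p,p}$ \cite{IKMZ}. The kernel of the monodromy on this group is spanned by the classes of tropical cycles \cite{AP}.
\end{remark}

We now choose the degenerate fibre $Y_0$.

\begin{lemma}
\label{lemma_model}
After a base change $t=s^d$, the family $Y^\circ_t$ has a projective semistable compactification near $s=0$, defined over $\Q$. Its central fibre $Y_0$ is stratified by complements of arrangements of hyperplanes defined over $\Q$.
\end{lemma}

\begin{proof}
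By ampleness, the heights $\lambda_j$ subdivide the Newton polytope of (\ref{eq_mirror}) into the simplices spanned by the origin and the generators of a cone of the fan. These simplices are unimodular. So in suitable monomial coordinates, every nonempty initial degeneration of (\ref{eq_mirror}) is the product of a torus with a hypersurface $\{1\pm z_1\pm\dots\pm z_l=0\}\subset(\C^*)^l$. The initial degenerations of a product are products of these, and in particular they are smooth.

After a base change, choose a projective unimodular subdivision which refines the polyhedral structure of the tropicalization \cite{KKMS}. The closure of the family in the associated toric scheme is then semistable, and the strata of its central fibre are the quotients of the initial degenerations by subtori of their torus factors (\cite{HK}, Sections 2 and 3). These strata have the required form.
\end{proof}

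Let $M(Y_0)$ be the motive of $Y_0$ in Voevodsky's category over $\Q$, with rational coefficients. We set $H^{2p}_{\mathcal M}(Y_0,\Q(p))=\Hom(M(Y_0),\Q(p)[2p])$. Write $H^{2p}_{\lim}$ for the limit cohomology of the compactified fibres. Realization, specialization and restriction give the class map
\begin{equation}
\label{eq_class}
H^{2p}_{\mathcal M}(Y_0,\Q(p))\longrightarrow H^{2p}(Y_0,\Q)\longrightarrow H^{2p}_{\lim}\longrightarrow V_{\lim},
\end{equation}
where we omit the Tate twists. A \emph{Hodge class} in one of these mixed Hodge structures is a rational element of $W_{2p}\cap F^p$.

\begin{proposition}
\label{prop_motivic}
The image of (\ref{eq_class}) is the space of Hodge classes of $V_{\lim}$ which are killed by $N$.
\end{proposition}

\begin{proof}
The realization of a motivic class is a Hodge class, and the image of $H^{2p}(Y_0,\Q)$ is monodromy invariant. This gives one inclusion. For the other, we lift a Hodge class $v\in\ker N$ through the three arrows in turn.

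The variation $V_t$ is a quotient of a polarizable variation of Hodge structure, so it is a direct summand of it. Hence $v$ lifts to a Hodge class $v'\in H^{2p}_{\lim}$ killed by $N$.

By Lemma \ref{lemma_model} and the localization triangles, $M(Y_0)$ is a mixed Tate motive over $\Q$. In particular, the weight graded pieces of $H^{2p}(Y_0,\Q)$ are sums of Tate structures. Consider the Clemens--Schmid exact sequence \cite{Mor}
$$
H_{2n+2-2p}(Y_0,\Q)(-n-1)\longrightarrow H^{2p}(Y_0,\Q)\longrightarrow\ker\big(N|_{H^{2p}_{\lim}}\big)\longrightarrow0.
$$
Its first term has weights at least $2p$, and its second term has weights at most $2p$. So the preimage of the line $\Q v'$ is pure of weight $2p$, and therefore of type $(p,p)$. Thus any rational lift $v''\in H^{2p}(Y_0,\Q)$ of $v'$ is a Hodge class.

Finally, the triangulated category of mixed Tate motives over $\Q$ has a $t$-structure, and there are no morphisms of degree at least two between objects of its heart \cite{Lev}. The Hodge realization \cite{Hub} is $t$-exact, and it is fully faithful on the heart (\cite{DG}, Proposition 2.14). Let $C$ be the dual of $M(Y_0)$. By full faithfulness, $v''$ comes from a morphism $\Q(-p)\to H^{2p}(C)$. By the vanishing in degrees at least two, this morphism lifts to $\Q(-p)\to C[2p]$, which is the required motivic class.
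\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_mirror}]
By Theorem \ref{thm_iritani}, $W_{2p}\cap F^p=A^n\otimes\C$. So the only element of $W_{2p}\cap F^p$ which lifts $\alpha_\trop$ is $\alpha$ itself, and it is killed by $N$. It is rational in $V_{\lim}$ if and only if $G_X^{-1}\alpha\in A^*$. Since $G_X$ is an ambient class, this is equivalent to $\alpha\in H_\Gamma$. Hence (1) and (2) are equivalent by Theorem \ref{thm_main}. Conditions (2) and (3) are equivalent by Proposition \ref{prop_motivic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_example}]
By the Lefschetz hyperplane theorem, $A^{2k}$ is the space of homogeneous polynomials of degree $k$ in $x,y$ for $k\leq3$. By Poincar\'e duality in $A^*$, a class in $A^6$ killed by $ax+by$ is the same as a linear functional on cubics which vanishes on the multiples of $ax+by$. Up to scale there is exactly one such class $\alpha$, and it is given by
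$$
\int_X\alpha\cdot P(x,y)=P(b,-a).
$$
We have $\ch_1(X)=0$, and $\ch_5(X)\cdot\alpha=0$ for degree reasons. The Euler sequences give $\ch_3(X)=\frac16\big(4x^3+5y^3-(4x+5y)^3\big)$, so
$$
\int_X\ch_3(X)\cdot\alpha=\frac{4b^3-5a^3-(4b-5a)^3}{6}=-10(b-a)^2(b-2a).
$$
Condition (2) of Theorem \ref{thm_main} therefore holds exactly when $b=a$ or $b=2a$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lemma_local}}
\label{appendix}

The manifold $H$ will be the union of a Lagrangian cap and a non-exact filling of a loose Legendrian sphere. We use two facts about loose Legendrians of dimension at least two. The first is that a \emph{stabilization} is loose (\cite{Mur}; \cite{CE}, Sections 7.4 and 7.7). Here a stabilization takes two sheets of a front which meet along a cusp edge, and pushes the lower sheet above the upper sheet over a compact domain. The second is the following theorem.

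\begin{theorem}[Eliashberg--Murphy \cite{EM}, Theorem 2.3]
\label{thm_EM}
Suppose $n\geq3$, $W$ is a connected oriented $n$-manifold, and $f:W\to\C^n\setminus\{0\}$ is a proper exact Lagrangian immersion whose only singularities are finitely many transverse double points. Suppose that near $0$ it is the cone over a connected loose Legendrian in $S^{2n-1}$, and that the complement of its image contains arbitrarily large round balls. Let $I(f)$ be the number of double points, counted with signs if $n$ is even and modulo $2$ if $n$ is odd. If $I(f)=0$, then there is a compactly supported Hamiltonian regular homotopy from $f$ to an embedding.
\end{theorem}

We also need to know when Lagrangian surgery \cite{Pol} preserves gradings. A pair of transverse graded Lagrangian planes in $\C^k$ can be deformed, through such pairs, to $\R^k$ with grading $0$ and $i\R^k$ with grading $\pi\delta$. The number $\delta=\delta(P_0,P_1)\in k/2+\Z$ is an invariant of the pair.

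\begin{lemma}
\label{lemma_surgery}
Suppose $k\geq3$ and $\delta(P_0,P_1)=\pm(k-2)/2$. Then $P_0\cup P_1$ can be replaced near the origin by an embedded Lagrangian handle $S^{k-1}\times\R$ over which the gradings extend.
\end{lemma}

\begin{proof}
We may assume that $P_0=\R^k$ and $P_1=i\R^k$. Let $c$ be an embedded curve in $\C\setminus\{0\}$ which comes in along $\R_{>0}$, rounds the corner at the origin, and leaves along $\pm i\R_{>0}$. The handle is $\{c(\tau)u\mid u\in S^{k-1}\subset\R^k\}$. Its phase modulo $\pi$ is $\arg c'+(k-1)\arg c$. From one end to the other, this changes by $\mp\pi/2\pm(k-1)\pi/2=\pm(k-2)\pi/2$.
\end{proof}

In a cotangent bundle, the graph of $dS$ has a \emph{canonical grading}, obtained from the grading $0$ of the zero section by moving through the graphs of $\tau\,dS$. On $T^*\R^k=\C^k$ it is the sum of the arctangents of the eigenvalues of the Hessian of $S$. Suppose $S_1-S_0$ has a nondegenerate critical point of index $\mu$. Translating the fibres by $-dS_0$ and letting the eigenvalues tend to $\pm\infty$, we see that for the canonical gradings
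\begin{equation}
\label{eq_delta}
\delta(\operatorname{graph}dS_0,\operatorname{graph}dS_1)=k/2-\mu.
\end{equation}

\begin{lemma}
\label{lemma_filling}
For $n\geq3$ there is a loose Legendrian sphere $\Lambda\subset S^{2n-1}$ such that each of the following agrees with the cone over $\Lambda$ outside a compact set:
\begin{enumerate}
\item a proper Lagrangian immersion $F_0:\R^n\to\C^n$;
\item a connected, properly embedded, graded, spin Lagrangian $F\subset\C^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify the complement of a point in $S^{2n-1}$ with $(J^1\R^{n-1},dz-y\,dx)$. We can do this so that the front of the unknot $\R^n\cap S^{2n-1}$ consists of two sheets over a disc, joined along a cusp edge, and equal to $z=0$ and $z=1$ over a smaller disc $D'$.

The cone over this chart is a contractible open subset of $\C^n\setminus\{0\}$, with Liouville form $s(dz-y\,dx)$, $s>0$. We identify it symplectically with $T^*(\R_{>0}\times\R^{n-1})$, using the base coordinates $(s,x)$ and the fibre coordinates $(z,sy)$. The cone over the $1$-jet of $g(x)$ becomes the graph of $d(sg)$. So over $\R_{>0}\times D'$, the plane $\R^n$ consists of the zero section and the graph of $ds$.

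Let $\Sigma$ be a round sphere $S^{n-3}\subset D'$ if $n\geq4$, and a point of $D'$ if $n=3$. It has a tubular neighbourhood $\Sigma\times D^2$ in $D'$, with coordinate $r\in D^2$. Let $b=b_0(|r|^2)\geq0$ be a function with compact support in the interior of this neighbourhood, where $b_0(0)=1$ and $b_0'<0$ wherever $b_0>0$. Choose a nondecreasing function $\rho(s)$ such that
\begin{itemize}
\item $\rho(s)=0$ for $s\leq1$, and $\rho(s)=2s$ for large $s$;
\item $\rho'(s)=1$ has exactly one solution $s_0$, and $\rho''(s_0)>0$.
\end{itemize}
We define $F_0$ by replacing the lower sheet with the graph of $dS_0$, where $S_0=\rho(s)b(x)$. The upper sheet remains the graph of $dS_1$, where $S_1=s$. For large $s$ this is the cone over the Legendrian $\Lambda$ with sheets $z=2b$ and $z=1$. This is a stabilization of the unknot, so it is loose. This proves (1).

The double points of $F_0$ are the critical points of $S_1-S_0$, which are the solutions of $\rho'b=1$ and $\rho\,db=0$. The first equation forces $b>0$ and $\rho>0$. Hence the solutions form the set $\{s=s_0,\ r=0\}\cong\Sigma$. In the three variables $(s,r)$ the critical point is nondegenerate of index $1$, the negative direction being $s$. Neither $S_0$ nor $S_1$ depends on the point of $\Sigma$. So near its double locus, $F_0$ is the product of a transverse double point in $T^*\R^3$ with the zero section of $T^*\Sigma$.

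Since $\R^n$ is simply connected, $F_0$ has a grading, and we normalize it to be canonical on the lower sheet. As we approach the cusp edge, one eigenvalue of the Hessian tends to $+\infty$ on the upper sheet and to $-\infty$ on the lower sheet, while the others have the same limits. By continuity, the grading on the upper sheet is the canonical one minus $\pi$. Thus by (\ref{eq_delta}), the double point in $T^*\R^3$ has
$$
\delta=\frac32-1-1=-\frac12.
$$
This is the condition of Lemma \ref{lemma_surgery} for $k=3$. We insert the product of that handle with $\Sigma$, and obtain a connected, embedded, graded Lagrangian $F$.

As a manifold, $F$ is obtained from $\R^n$ by removing two copies of $\Sigma\times D^3$ and gluing in $\Sigma\times S^2\times[0,1]$. The two copies lie over the same subset of the contractible base $\R_{>0}\times D'$, and each sheet projects diffeomorphically to this base. So the spin structure of $\R^n$ induces the same spin structure on $\Sigma$ from both copies, and it extends over the handle. This proves (2).
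\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma_local}]
We construct an immersion with a loose end, correct its number of double points, and then apply Theorem \ref{thm_EM}.

\emph{Step 1.} Orient $P_0$ and $P_1$ by their gradings, and let $W_1=P_0\#P_1$ be their abstract oriented connected sum. Let $E_j\subset W_1$ be the complement of a large open ball in $P_j$. Let $D\subset W_1$ be a closed disc disjoint from $E_0\cup E_1$. We identify $D$, preserving orientations, with a disc in the domain of $F_0$ so large that $F_0$ is conical near its boundary. On a neighbourhood of $A=E_0\cup E_1\cup D$ we now have a graded Lagrangian immersion, given by the two inclusions and by $F_0$.

This extends to a graded formal Lagrangian immersion of $W_1$. Indeed, the linear framings of $P_0$ and $P_1$ extend to a stable framing of their connected sum. In this framing, the stabilized differential and the grading together define a map from $A$ to the universal cover of $GL_m(\C)$, for $m$ large. This map is constant on each $E_j$, and $D$ is contractible. So it is null-homotopic and extends over $W_1$. Since $GL_m(\C)/GL_n(\C)$ is $2n$-connected, the extension can be destabilized relative to $A$.

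The symplectic form of $\C^n$ is exact and $H^1(A,\R)=0$, so the relative cohomological condition of Theorem \ref{thm_GL} holds. We obtain a graded Lagrangian immersion of $W_1$ with the prescribed restriction to $A$.

Now replace its restriction to $D$ by the part of the cone over $\Lambda$ between $F_0(\partial D)$ and the origin, with the origin removed. After a small compactly supported perturbation, we have a proper graded Lagrangian immersion
$$
f:W\longrightarrow\C^n\setminus\{0\},\qquad W=W_1\setminus\{\text{point}\},
$$
with finitely many transverse double points. It is the cone over $\Lambda$ near $0$ and $P_0\cup P_1$ near infinity. It is exact because $W$ is simply connected.

\emph{Step 2.} We modify $f$ in a compact set so that $I(f)=0$. Suppose $K$ is a closed connected spin manifold with an exact graded Lagrangian immersion into $\C^n$. After a translation and a perturbation, it avoids $0$, meets $f$, and is in general position. Choose one point of intersection with $f$, and shift the grading of $K$ so that Lemma \ref{lemma_surgery} applies there. The surgery gives an exact graded Lagrangian immersion of the spin manifold $W\#K$, with the same ends as $f$.

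We take for $K$ a product of two Whitney spheres. These are exact and graded, including the figure eight curve in dimension one.

Suppose $n$ is even. Push $f$ off itself along $i\cdot df(v)$, where $v$ is a vector field on $W$ which is radial on the ends. The intersection number of $f$ with this push-off is $2I(f)\pm\chi(W)$ plus a constant, where the sign and the constant depend only on $n$ and the ends. On the other hand, this intersection number depends only on the ends, because $H_n(\C^n\setminus\{0\})=0$. The choices $K=S^1\times S^{n-1}$ and $K=S^2\times S^{n-2}$ change $\chi(W)$ by $-2$ and $+2$. So they change $I(f)$ by one in opposite directions, and we can reach $I(f)=0$.

Suppose $n$ is odd. Take $K=S^1\times S^{n-1}$, immersed by the product $g\times h$ of the Whitney immersions. We claim that $g\times h$ is smoothly regularly homotopic to an embedding. Let $\nu$ be a unit normal field of $g$. Choose functions $\psi$ on $S^1$ and $\varphi$ on $S^{n-1}$ which separate the two preimages of the double points of $g$ and $h$ respectively, and choose a nonzero $e\in\C^{n-1}$. Consider
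$$
(u,v)\longmapsto\big(g(u)+\varepsilon\varphi(v)\nu(u),\ h(v)+R\psi(u)e\big).
$$
Increasing $R$ with $\varepsilon=0$ separates the two branches of $g$. A small $\varepsilon>0$ then separates the two branches of $h$, which proves the claim.

Hence $K$ has an even number of double points. It also meets $f$ in an even number of points, since $H_n(\C^n\setminus\{0\})=0$. The surgery removes one double point, so it changes the parity of $I(f)$. Again we can reach $I(f)=0$.

\emph{Step 3.} The image of $f$ is contained in the union of two planes and a bounded set, so its complement contains arbitrarily large balls. By Theorem \ref{thm_EM}, $f$ can be deformed with compact support to a Lagrangian embedding. The grading is carried along and does not change on the ends.

In a small ball around $0$, the embedded Lagrangian is the cone over $\Lambda$. We replace this cone by a sufficiently small rescaling of $F$. Since $\Lambda$ is connected, the gradings match after shifting the grading of $F$. Since $\Lambda$ is a sphere of dimension at least two, the spin structures match too. The result is the required Lagrangian $H$.
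\end{proof}

\end{document}
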